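\documentclass{amsart}
\usepackage{amssymb, mathtools, hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pp}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cB}{\mathcal B}
\newcommand{\cI}{\mathcal I}
\newcommand{\cU}{\mathcal U}
\newcommand{\gH}{\mathbf H}
\newcommand{\gI}{\mathbf I}
\newcommand{\gM}{\mathbf M}
\newcommand{\gN}{\mathbf N}
\newcommand{\gP}{\mathbf P}
\newcommand{\gQ}{\mathbf Q}
\newcommand{\gS}{\mathbf S}
\newcommand{\gU}{\mathbf U}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Hom}{\operatorname{Hom}}
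\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\HH}{\operatorname{HH}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\infl}{\operatorname{infl}}
\newcommand{\cInd}{\operatorname{c-Ind}}
\newcommand{\height}{\operatorname{ht}}
\newcommand{\Bun}{\operatorname{Bun}}
\newcommand{\Gr}{\operatorname{Gr}}

\title{Cohomology of Chevalley groups over close local fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let~$G$ be a split, simply connected, almost-simple group, and let~$K$ be a finite extension of~$\bQ_p$ with residue field~$k$.
We prove that, in any given range of degrees and for coefficients of any given level, the mod~$p$ cohomology of~$G(\cO_K)$ is the tensor product of the cohomology of~$G(k[[t]])$ with~$H^*(G(K),k)$, as soon as~$K$ is sufficiently ramified.
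There is no assumption on~$p$.
We deduce a version of Kazhdan's isomorphism for mod~$p$ Hecke $\Ext$-algebras, and the injectivity of inflation from the finite group~$G(k)$ to~$G(\cO_K)$ in the same range.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction.}
Fix a finite field~$k$ of order $q=p^f$, and a split, simply connected, almost-simple group scheme~$G$ over~$\bZ$, with Coxeter number~$h$.
Let~$K/\bQ_p$ be a finite extension with residue field~$k$, uniformizer~$\varpi$ and ramification degree~$e$.
Dotto and Le~Hung~\cite{DLH} proved that $H^*(G(\cO_K),k)$ is an exterior algebra when $e=1$ and $p>h+1$.
They start from Lazard's theory~\cite{Lazard}, which applies to the pro-$p$ Iwahori subgroup when $eh<p-1$.
For given~$G$ and~$p$, this condition excludes all but finitely many values of~$e$.
This paper is about what happens when~$e$ is large.

Let $F=k((t))$ and $Q_a=G(k[t]/t^a)$.
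For $a\le e$ we have $\cO_K/\varpi^a=k[t]/t^a$, so that~$Q_a$ is a quotient of both~$G(\cO_K)$ and~$G(\cO_F)$.
Following Deligne~\cite{Deligne} and Kazhdan~\cite{Kazhdan}, one regards~$F$ as the limit of~$K$ as $e\to\infty$.
Kazhdan showed that Hecke algebras of fixed level are eventually constant in this limit; see \cite{Ganapathy, LiHuerta, Dhar} for more general groups and coefficients.
Cohomology with mod~$p$ coefficients behaves differently, because it depends on congruence subgroups of level comparable to~$e$.
For instance, $H^2(G(K),k)$ detects whether~$K$ contains a nontrivial $p$-th root of unity.
Our main result is that the difference between the two characteristics is a single tensor factor, which does not depend on the coefficients.

\begin{thm}\label{main}
Let $m\ge1$ and $n\ge0$. There exist integers $e_0\ge b\ge m$, depending only on $(G,k,m,n)$, such that the following are true for every~$K$ with $e\ge e_0$, every $k[Q_m]$-module~$V$, and every $i\le n$.
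\begin{enumerate}
\item Inflation $H^i(Q_b,V)\to H^i(G(\cO_F),V)$ is surjective, and inflation from~$Q_b$ to~$G(\cO_K)$ factors through it. This defines a map
\[
\infl: H^i(G(\cO_F),V)\to H^i(G(\cO_K),V).
\]
\item The map $x\otimes y\mapsto \infl(x)\cup\res(y)$ is an isomorphism
\[
\bigoplus_{r+s=i}H^r(G(\cO_F),V)\otimes_k H^s(G(K),k)\xrightarrow{\ \sim\ } H^i(G(\cO_K),V).
\]
\end{enumerate}
\end{thm}

\begin{rk}
\begin{enumerate}
\item The prime~$p$ is arbitrary, $K$ may be wildly ramified, and~$G(\cO_K)$ may have $p$-torsion. By Shapiro's lemma, the theorem also holds for Iwahori subgroups, their pro-$p$ Sylow subgroups, and all other open subgroups of~$G(\cO_K)$ of fixed level.
\item We have $H^1(G(K),k)=0$ and $H^2(G(K),k)=\Hom(\mu(K),k)$, by~\cite{Moore, Matsumoto}. So if $\zeta_p\notin K$ and~$e$ is large, $\infl$ is an isomorphism in degrees at most two.
\end{enumerate}
\end{rk}

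It is observed in~\cite[Remark~1.2]{DLH} that, when $e=1$, the Hochschild--Serre spectral sequence for $G(\cO_K)\to G(k)$ must have many nonzero differentials.
For large~$e$, those that reach the bottom row vanish in any given range of degrees.

\begin{corollary}\label{finite group}
Let $n\ge0$. If~$e$ is large enough, then
\[
H^i(G(k),V)\to H^i(G(\cO_K),V)
\]
is injective for all $i\le n$ and all $k[G(k)]$-modules~$V$.
In particular, $H^*(G(\cO_K),\bZ_p)$ has nonzero torsion for all sufficiently large~$e$.
\end{corollary}

This applies even to groups without $p$-torsion, such as $\SL_d(\cO_K)$ with $d<p-1$ and~$e$ prime to $p-1$.
So the cohomology of these groups, as~$e$ grows, contains all of the cohomology of~$\SL_d(k)$ in its defining characteristic.

The motivation of~\cite{DLH} comes from the Hecke $\Ext$-algebras of the categorical mod~$p$ Langlands program.
For $L\in\{K,F\}$ and finite-dimensional $k[Q_m]$-modules $V,V'$, the Cartan decomposition gives
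\[
\Ext^i_{G(L)}\bigl(\cInd_{G(\cO_L)}^{G(L)}V,\ \cInd_{G(\cO_L)}^{G(L)}V'\bigr)=\bigoplus\nolimits_\lambda \cE^i_L(V,V')_\lambda,
\]
where~$\lambda$ runs through the dominant cocharacters.
We obtain a derived form of Kazhdan's isomorphism.

\begin{thm}\label{Kazhdan}
Fix $m,n$ and a finite set~$\Lambda$ of dominant cocharacters. If~$e$ is large enough, there are isomorphisms
\[
\bigoplus_{r+s=i}\cE^r_F(V,V')_\lambda\otimes_k H^s(G(K),k)\xrightarrow{\ \sim\ }\cE^i_K(V,V')_\lambda
\]
for all $V,V'$ as above, $i\le n$ and $\lambda\in\Lambda$.
They preserve the Yoneda product of two classes whenever the total degree is at most~$n$ and the product of the two double cosets is a union of double cosets indexed by~$\Lambda$.
\end{thm}

Here is an outline of the proof.
Take a sequence of fields~$K_\nu$ with $e_\nu\to\infty$, and form the ultraproduct of the cohomology of the level~$a$ congruence subgroups of~$G(K_\nu)$.
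The colimit over~$a$ is a smooth representation~$\cG^*$ of~$G(F)$.
The main point is Theorem~\ref{germs}, which says that~$G(F)$ acts trivially on~$\cG^*$.
Since $G(F)$ has no higher cohomology with trivial coefficients (Section~\ref{equal characteristic}), it follows that~$\cG^*$ is the ultraproduct of the $H^*(G(K_\nu),k)$, and Theorem~\ref{main} is then formal.

To see that a smooth representation is trivial, it is enough to show that a root subgroup acts unipotently.
So we need to prove that conjugating a cohomology class by~$u_\alpha(c)$ depends polynomially on~$c$, with a degree bound that is uniform in the field.
A d\'evissage reduces this to truncated loop groups over~$k$, which are treated in Section~\ref{polynomiality}.
There we write the cohomology of the group of $k$-points as the Hochschild homology of a category of algebraic representations, twisted by Frobenius.
Pushforward along Frobenius contracts weights, so every class of bounded degree comes from a complex with bounded weights.
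Demazure functors move this complex along an apartment without enlarging its weights, and the degree bound follows.

\begin{rk}
Several ingredients are taken from earlier work.
Applying Lang's theorem to the coordinate ring, and then truncating by weights, is the approach of Bendel, Nakano and Pillen to finite groups of Lie type~\cite{BNP}.
Estimates on base~$p$ expansions of weights go back to~\cite{CPSK}.
The proof of Proposition~\ref{arcs} follows arguments of Teleman in characteristic zero~\cite{TelemanBWB, TelemanQ}.
Theorem~\ref{germs} concerns the congruence subgroup of an idempotent ideal, and can be viewed as an analogue in fixed rank of the excision theorem of Suslin and Wodzicki~\cite{SW}.
\end{rk}

\begin{rk}
The proof gives no explicit value of~$e_0$, so it says nothing about intermediate values of~$e$.
We also do not compute the two factors in Theorem~\ref{main}. Note that the first one contains $H^*(G(k),V)$ as a direct summand.
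\end{rk}

\section{Background.}\label{background}
All representations have coefficients in~$k$.
The letter~$L$ denotes either~$F$, with $\varpi=t$, or a field~$K$ as in the introduction.
A statement holds \emph{for $e\gg0$} if it holds for all pairs $(K,\varpi)$ such that~$e$ exceeds a bound depending on $G$, $k$ and the integers fixed beforehand.

\subsection{Reductive groups.}
Fix a pinning of~$G$, with maximal torus~$T$, roots~$\Phi$ and root homomorphisms~$u_\beta$. Let $\mathfrak g=\operatorname{Lie}G$.
Let~$\alpha$ be the highest root, $U$ its root subgroup, and $\iota:\SL_2\to G$ the associated homomorphism.
Since~$\alpha$ is long, $|\langle\beta,\alpha^\vee\rangle|\le2$ for all $\beta\in\Phi$.
We give $X^*(T)_{\mathbb R}$ the Weyl-invariant Euclidean norm with $|\alpha|=1$.

Let $N_a=N_a(L)$ be the kernel of $G(\cO_L)\to G(\cO_L/\varpi^a)$.
Let~$\Sigma$ be the set of simple affine roots, and write $P_J\subset G(L)$ for the standard parahoric subgroup of type $J\subsetneq\Sigma$. Thus $I=P_\emptyset$ is an Iwahori subgroup.

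\subsection{Group cohomology.}
Cohomology and $\Ext$-groups of locally profinite groups are computed in the category of smooth representations.
The chain complex of the building gives a spectral sequence
\begin{equation}\label{building}
E_1^{r,s}=\bigoplus_{|\Sigma\setminus J|=r+1}H^s(P_J,\pi)\Rightarrow H^{r+s}(G(L),\pi),
\end{equation}
in which~$d_1$ is an alternating sum of restriction maps.

If~$Z$ is a finite $\mathbb F_p$-vector space, we put $Z^\vee=\Hom_{\mathbb F_p}(Z,k)$.
Then $H^*(Z,k)$ is functorially isomorphic to $\wedge Z^\vee\otimes\operatorname{Sym}Z^\vee$ if~$p$ is odd, and to $\operatorname{Sym}Z^\vee$ if $p=2$.
If $L=K$ and $a\ge2e$, then~$N_a$ is uniform and $N_a^p=N_{a+e}$. By~\cite[V.2.5.7.1]{Lazard},
\begin{equation}\label{uniform}
H^*(N_a,k)=\wedge(N_a/N_{a+e})^\vee.
\end{equation}

\subsection{Loop groups.}\label{loop groups}
Bold letters denote affine group schemes over~$k$, and~$\sigma$ denotes their $q$-Frobenius endomorphism.
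We write $\gP_J,\gI,\gN_a$ for the usual subgroup schemes of the loop group of~$G$ whose $k$-points are $P_J,I,N_a\subset G(F)$.
Let $z\in\Gm$ act on these by $t\mapsto z^{q-1}t$, and put $\hat\gP_J=\gP_J\rtimes\Gm$ and $\hat\gI=\gI\rtimes\Gm$.
Then $\hat\gP_J(k)=P_J\times k^\times$, which has the same cohomology as~$P_J$.

Let $X=X^*(T\times\Gm)$, and write~$\bar\mu$ for the restriction of $\mu\in X$ to~$T$.
The set~$\Sigma$ is a basis of~$X_\bQ$, and we let $\height:X\to\bQ$ be the linear form equal to~$1$ on~$\Sigma$.
The coroots~$\beta^\vee$, for $\beta\in\Sigma$, span $X_*(T)$ and satisfy a linear relation with positive coefficients. Hence
\begin{equation}\label{both signs}
\text{if }\bar\mu\ne0,\text{ then }\langle\mu,\beta^\vee\rangle\text{ is positive for some }\beta\in\Sigma\text{ and negative for another.}
\end{equation}

Suppose a torus acts on a unipotent group~$\gU$, preserving a central series whose quotients are copies of~$\mathbb G_a$, with weights in a set~$\Psi$.
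By~\cite[I.4.27]{Jantzen} and the Hochschild--Serre spectral sequence, every weight of $H^i(\gU,k)$ is a sum of at most~$i$ terms $-p^c\beta$, with $\beta\in\Psi$ and $c\ge0$.
The same holds for the kernel of~$\sigma$ on~$\gU$, with the further condition $c\le f$.

\subsection{Demazure functors.}\label{Demazure}
Write $\cD(\gH)$ for the bounded derived dg category of finite-dimensional representations of~$\gH$.
The weights of a complex are by definition the weights of its cohomology.
Suppose that $\gH'\subset\gH$ is the preimage of a Borel subgroup in a split reductive quotient.
Then $\res:\cD(\gH)\to\cD(\gH')$ has right adjoint $\ind=R\Gamma(\gH/\gH',-)$ and left adjoint $Y\mapsto(\ind Y^*)^*$.
By Kempf's theorem, $\ind\circ\res\cong\operatorname{id}$.

Suppose furthermore that $\gH/\gH'=\bP^1$, and let~$\beta$ be the root of the Borel subgroup. For a character~$\mu$, the weights of~$\ind\mu$ are
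\begin{equation}\label{Demazure weights}
\begin{aligned}
&\mu,\ \mu+\beta,\ \ldots,\ s_\beta\mu &&\text{if }\langle\mu,\beta^\vee\rangle\le0,\\
&\mu-\beta,\ \ldots,\ s_\beta\mu+\beta &&\text{if }\langle\mu,\beta^\vee\rangle>0.
\end{aligned}
\end{equation}
In the first case $\ind\mu$ is a module that surjects onto~$\mu$. The second list is empty if $\langle\mu,\beta^\vee\rangle=1$. See~\cite[II.5.2]{Jantzen}.

\subsection{Hochschild homology.}\label{Hochschild}
If~$Y$ is a complex of representations of $\gH\times\gH$, we write~$Y_\sigma$ for its pullback to~$\gH$ along $(\sigma,\operatorname{id})$.
Let~$\gH$ be smooth and connected, or an inverse limit of such groups along surjections.
By Lang's theorem, $\cO(\gH)_\sigma$ is induced from the trivial representation of~$\gH(k)$.
So, for every representation~$W$ of~$\gH$, restriction to~$\gH(k)$ and evaluation at the identity give an isomorphism
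\begin{equation}\label{Lang}
R\Gamma(\gH,\cO(\gH)_\sigma\otimes W)\cong R\Gamma(\gH(k),W).
\end{equation}

Now let~$\gH$ be $\hat\gP_J$ or $\hat\gI/\gN_a$, and let~$W$ be finite-dimensional.
For a full subcategory $\mathcal C\subset\cD(\gH)$, let $\HH(\mathcal C,W)$ be the Hochschild chain complex of~$\mathcal C$ with coefficients in the bimodule
\[
(Y_1,Y_2)\mapsto\RHom(\sigma^*Y_1,Y_2\otimes W).
\]
We grade it cohomologically. The next lemma is a standard computation of a categorical trace.

\begin{lemma}\label{trace}
There is an isomorphism $\HH(\cD(\gH),W)\cong R\Gamma(\gH(k),W)$, compatible with restriction.
Every class in the image of $\HH(\mathcal C,W)$ comes, via~\eqref{Lang}, from $H^*(\gH,Y_\sigma\otimes W)$ for some morphism $Y\to\cO(\gH)$, where~$Y$ lies in the thick subcategory generated by the $Y_1^*\boxtimes Y_2$ with $Y_1,Y_2\in\mathcal C$.
\end{lemma}
\begin{proof}
The functor $(Y_1,Y_2)\mapsto Y_1^*\boxtimes Y_2$ is a Morita equivalence from $\cD(\gH)^{\mathrm{op}}\otimes\cD(\gH)$ to $\cD(\gH\times\gH)$. Indeed, it is fully faithful by the K\"unneth formula, and its image contains all simple modules.
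Since $\cO(\gH)$ is induced from the diagonal subgroup, we have
\[
\RHom(Y_1^*\boxtimes Y_2,\cO(\gH))=\RHom(Y_2,Y_1).
\]
So the diagonal bimodule corresponds to the ind-object~$\cO(\gH)$.
The coefficient bimodule corresponds to the functor $Y\mapsto R\Gamma(\gH,Y_\sigma\otimes W)$.
The Hochschild complex is the tensor product of these two bimodules, hence the value of this functor on~$\cO(\gH)$. This proves the first claim.

The diagonal bimodule of~$\mathcal C$ is a filtered colimit of representable functors on the thick subcategory in the statement, each equipped with a map to~$\cO(\gH)$. This proves the second claim.
\end{proof}

Suppose that~$\gH$ is~$\hat\gI$ or $\hat\gI/\gN_a$, with unipotent radical~$\gU$.
For characters $\mu,\mu'$, the complex $\RHom(\mu,\mu')$ is the part of weight $\mu-\mu'$ in the normalized cochain complex of~$\gU$.
It is~$k$ if $\mu=\mu'$. Otherwise it lies in degrees at least~$1$, and vanishes unless $\height\mu'\ge\height\mu+1$.
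For $S\subset X$, write $\HH_S(W)$ for the Hochschild complex of the thick subcategory generated by~$S$.
By Morita invariance, it is computed by the normalized complex
\begin{equation}\label{cyclic bar}
\bigoplus\RHom(\mu_0,\mu_1)[1]\otimes\cdots\otimes\RHom(\mu_{l-1},\mu_l)[1]\otimes\RHom(\sigma^*\mu_l,\mu_0\otimes W).
\end{equation}
The sum is over $l\ge0$ and sequences in~$S$ of strictly increasing height.
Since $\sigma^*\mu_l=q\mu_l$, a summand vanishes unless
\begin{equation}\label{height bound}
(q-1)\height\mu_l\le\max\{\height\omega:\omega\text{ is a weight of }W\}.
\end{equation}

Finally, take $W=k$. An exact functor~$D$ with a morphism $\sigma^*D\to D\sigma^*$ induces a map $\HH(D)$, compatibly with composition; compare~\cite[Section~2]{Polishchuk}.
If $D\to D'$ is a morphism of such pairs, with cone~$D''$, then $\HH(D')=\HH(D)+\HH(D'')$.
To see this, note that the category of arrows has a $\sigma^*$-stable semiorthogonal decomposition into the objects $0\to Y$ and the objects $\operatorname{id}:Y\to Y$.
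Its Hochschild homology splits accordingly, and the identity relating source, target and cone is clear on each summand.

\section{Equal characteristic.}\label{equal characteristic}
In this section $L=F$. We prove the following auxiliary result.

\begin{thm}\label{vanishing}
We have $H^i(G(F),k)=0$ for all $i>0$.
\end{thm}

We begin with its counterpart for rational cohomology.

\begin{pp}\label{arcs}
We have $H^i(\gI,k)=0$ for all $i>0$.
\end{pp}
\begin{proof}
Let $\Bun$ be the smooth stack of $G$-bundles on~$\bP^1_k$. We first show that $R\Gamma(\Bun,\cO)=k$.
The stack is stratified by the $Z_\lambda=B\operatorname{Aut}(\mathcal F_\lambda)$, for dominant cocharacters~$\lambda$, and is exhausted by open finite unions of strata.
The cocharacter~$\lambda$ is central in a Levi factor of the smooth group $\operatorname{Aut}(\mathcal F_\lambda)$.
It has positive weights on the unipotent radical, and negative weights on the normal space $\mathcal N=H^1(\bP^1,\operatorname{ad}\mathcal F_\lambda)$.
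If $\lambda\ne0$ then $\mathcal N\ne0$, since a nonzero element of the coroot lattice is not minuscule.

Up to a shift, the local cohomology of~$\cO$ along~$Z_\lambda$ has an exhaustive filtration with quotients $(\operatorname{Sym}^c\mathcal N^*)^*\otimes\det\mathcal N$.
If $\lambda\neq0$, the cohomology of the unipotent radical with these coefficients has negative weights, so they have no cohomology on~$Z_\lambda$.
Hence $R\Gamma(\Bun,\cO)=R\Gamma(BG,\cO)=k$.

Let $G[t]$ be the ind-group $R\mapsto G(R[t])$, and let~$\Gr$ be the affine Grassmannian at~$\infty$.
Then $\Gr\to\Bun$ is a $G[t]$-torsor~\cite[Theorem~3]{DS}.
Since~$G$ is simply connected, $\Gr$ is the union of its Schubert varieties, each of which has $R\Gamma(\cO)=k$; see~\cite{Faltings} or \cite[Theorems~0.2 and~0.3]{PR}.
The \v Cech nerve of the torsor has terms $G[t]^r\times\Gr$.
By descent, the cochain complex $\cO(G[t]^\bullet)$ therefore has cohomology~$k$.

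Now compare~$G[t]$ with the arc group~$G[[t]]$.
Fix affine coordinates on~$G$.
The ring $\cO(G[t]^r)$ is the inverse limit, over~$c$, of the quotients of $\cO(G[[t]]^r)$ by the coefficients of $t^{c+1},t^{c+2},\ldots$ in these coordinates.
Hence the two rings have the same graded piece in each weight for the action of~$\Gm$ rescaling~$t$.
Each graded piece is a direct factor of the cochain complex, and $\cO(G[[t]]^r)$ is the direct sum of its graded pieces.
So $R\Gamma(G[[t]],k)=k$.
Since $G[[t]]/\gI$ is the flag variety of~$G$, Kempf's theorem gives $R\Gamma(\gI,k)=k$.
\end{proof}

Fix $i>0$, and identify $H=H^i(I,k)$ with $H^i\HH(\cD(\hat\gI),k)$.
For $J\subsetneq\Sigma$, let $D_J=\res\circ\ind$ be the endofunctor of~$\cD(\hat\gI)$ attached to~$\hat\gP_J$.
By adjunction there is a morphism $\sigma^*\ind\to\ind\sigma^*$, compatible with the unit and counit.
Since $\ind\circ\res\cong\operatorname{id}$, the operator $\epsilon_J=\HH(D_J)$ is an idempotent on~$H$, and restriction identifies $H^i(P_J,k)$ with~$\epsilon_JH$.

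If $s_{\beta_1}\cdots s_{\beta_l}$ is a reduced expression for the longest element of type~$J$, the counits give isomorphisms
\[
D_J\xleftarrow{\sim}D_{\beta_1}\cdots D_{\beta_l}D_J\xrightarrow{\sim}D_{\beta_1}\cdots D_{\beta_l},
\]
by~\cite[II.14.15]{Jantzen}.
Thus $\epsilon_J=\epsilon_{\beta_1}\cdots\epsilon_{\beta_l}$.
In particular the~$\epsilon_\beta$ satisfy the braid relations, and~$\epsilon_w$ is defined for every~$w$ in the affine Weyl group.
Let~$\tau$ be the product of the $1-\epsilon_\beta$, for $\beta\in\Sigma$, in some order.

\begin{lemma}\label{nilpotence}
Let $x\in H$. Then $\epsilon_wx=0$ if~$w$ is long enough, and $\tau^cx=0$ if~$c$ is large enough.
\end{lemma}
\begin{proof}
Call $\mu\in X$ \emph{negligible} if $\bar\mu=0$ or $\height\mu>0$.
Suppose that~$S$ consists of negligible weights.
By~\eqref{height bound}, only weights with $\bar\mu=0$ contribute to the complex~\eqref{cyclic bar} for $\HH_S(k)$.
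By Proposition~\ref{arcs}, the only summand that can have cohomology is the one with $l=0$ and $\mu_0=0$.
So $H^i\HH_S(k)=0$.

The class~$x$ comes from $\HH_S(k)$ for some finite set~$S$.
For the first claim it is therefore enough to show, for each~$\mu$, that all weights of $D_{\beta_1}\cdots D_{\beta_l}\mu$ are negligible when the word is reduced and long enough.

By~\eqref{Demazure weights}, each step does one of three things to a weight.
It may leave it unchanged, which is only possible if $\langle\mu,\beta^\vee\rangle\le0$.
It may preserve~$|\bar\mu|$ and raise the height by at least~$1$.
Or it may strictly decrease~$|\bar\mu|$, and change the height by a bounded amount.
The number of steps of the third kind is bounded.
Proper subsets of~$\Sigma$ generate finite groups, so a long reduced word is a concatenation of many blocks, each involving every $\beta\in\Sigma$.
By~\eqref{both signs}, a weight with $\bar\mu\ne0$ cannot be unchanged throughout a block.
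So eventually either $\bar\mu=0$ or the height is positive.

For the second claim, $1-\epsilon_\beta$ is induced by the cone of $D_\beta\to\operatorname{id}$.
This functor acts on weights in the same three ways, except that a weight can now be unchanged only if $\langle\mu,\beta^\vee\rangle>0$.
The same argument applies.
\end{proof}

\subsection{Proof of Theorem~\ref{vanishing}.}
By Lemma~\ref{nilpotence}, $H$ is a union of finite-dimensional modules over the algebra generated by the~$\epsilon_\beta$.
Let $y\ne0$ lie in a simple subquotient, and choose~$w$ of maximal length with $\epsilon_wy\ne0$.
Each~$\epsilon_\beta$ either fixes or kills $\epsilon_wy$, so the subquotient is one-dimensional.
Let~$\Sigma'$ be the set of~$\beta$ such that~$\epsilon_\beta$ acts on it by~$1$.
The two claims of Lemma~\ref{nilpotence} show that $\Sigma'\ne\Sigma$ and $\Sigma'\ne\emptyset$.

Row~$i$ of~\eqref{building} is the complex $\bigoplus_J\epsilon_JH$, which is an exact functor of~$H$.
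On our subquotient this functor gives $\bigoplus_{J\subset\Sigma'}k$, the augmented chain complex of a nonempty simplex.
So row~$i$ is exact for all $i>0$.
Row~$0$ computes the cohomology of an alcove, and the theorem follows.\qed

\section{Conjugation by a root subgroup.}\label{polynomiality}
Let $\gamma=\alpha^\vee(\varpi)\in G(L)$. For integers $j\ge1$ and $u,l\ge0$, define
\begin{gather*}
\Gamma_j(u)=\gamma^{-j}N_{u+3j}\gamma^j,\qquad U_j=U(\varpi^{-2j}\cO_L),\\
\mathfrak g_j=\operatorname{Ad}(\gamma^{-j})\bigl(\varpi^{3j}\mathfrak g(\cO_L)\bigr),\qquad Z_j(l)=\mathfrak g_j/\varpi^l\mathfrak g_j.
\end{gather*}
Conjugation by~$\gamma$ changes the valuation of a root coordinate by at most~$2$.
So $\Gamma_j(u)$ and~$\mathfrak g_j$ decrease with~$j$, and $N_{5j}\subset\Gamma_j(0)\subset N_j$.
The groups~$U_j$ increase with~$j$, and~$U_j$ normalizes $\Gamma_j(u)$ and~$\mathfrak g_j$.

Let $E\ge1$, with $E\le e$ if $L=K$.
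A \emph{coefficient system} of degree~$d$ and length at most~$E$ is a direct system $W=(W_j)$ obtained as a tensor product of exterior and symmetric powers, of total degree~$d$, of the systems $(Z_j(l)^\vee)$ with $l\le E$.
The group $\Gamma_j(E)$ acts trivially on~$W_j$.
Write~$\mathfrak u_j$ for the augmentation ideal of~$k[U_j]$.
The goal of this section is the following uniform bound.

\begin{thm}\label{bounded degree}
Assume that $L=F$. For all $n,d\ge0$ and $j_0\ge1$, there exists~$M$ with the following property.
For every $E\ge1$, every coefficient system~$W$ of degree~$d$ and length at most~$E$, and every $j>j_0$, the image of
\[
H^n(\Gamma_{j_0}(0)/\Gamma_{j_0}(E),W_{j_0})\to H^n(\Gamma_j(0)/\Gamma_j(E),W_j)
\]
is killed by~$\mathfrak u_j^M$.
\end{thm}

We assume $L=F$ for the rest of the section, and give these objects an algebraic structure.
For $j\in\frac12\bZ_{>0}$, let $\boldsymbol\Gamma_j(u)$ be the Moy--Prasad subgroup scheme of depth $u+3j$ at the point~$j\alpha^\vee$ of the apartment.
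Its $\beta$-coordinate has valuation at least $u+3j-j\langle\beta,\alpha^\vee\rangle$, and its torus part has depth $u+3j$.
These groups decrease with~$j$, and their $k$-points are $\Gamma_j(u)$ when $j\in\bZ$.
Put
\[
\gM_j=\boldsymbol\Gamma_j(0)/\boldsymbol\Gamma_j(E).
\]
Let~$\gS_j$ be the conjugate of the arc group $\SL_2[[t]]$ by $\operatorname{diag}(t^{-2j},1)$.
It acts on~$\gM_j$ by conjugation through~$\iota$.
The group $\gS_j\cap\gS_{j+1/2}$ is an Iwahori subgroup of both~$\gS_j$ and~$\gS_{j+1/2}$.
Let
\[
\gH_j=(\gM_j\times\gM_j)\rtimes\gS_j,
\]
with~$\gS_j$ acting diagonally. It acts on~$\cO(\gM_j)$.
Weights of representations of~$\gS_j$ or~$\gH_j$ refer to the diagonal torus of~$\SL_2$, and are integers.

The space $Z_j(l)^\vee$ is the direct sum of the Frobenius twists of order $0,\ldots,f-1$ of the $k$-linear dual of~$Z_j(l)$.
So~$W_j$ is a rational representation of $\gamma^{-j}G[[t]]\gamma^j$, compatibly with the transition maps, and its $T$-weights have norm at most~$dq$.

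\subsection{Contraction of weights.}

\begin{lemma}\label{contraction}
Let $\gQ=\hat\gI/\gN_a$, and let~$W$ be a finite-dimensional representation of~$\gQ$ whose weights satisfy $|\bar\omega|\le C_0$. Put $C=(C_0+nq)/(q-1)$.
Then every class in $H^n(\gQ(k),W)$ comes from $H^n(\gQ,Y_\sigma\otimes W)$ for some $Y\to\cO(\gQ)$, where $Y\in\cD(\gQ\times\gQ)$ has only weights $(\mu,\mu')$ with $|\bar\mu|,|\bar\mu'|\le C$.
\end{lemma}
\begin{proof}
Let $S=\{\mu\in X:|\bar\mu|\le C\}$.
By Lemma~\ref{trace}, it suffices to prove that the quotient $\HH_X(W)/\HH_S(W)$ of the complexes~\eqref{cyclic bar} has no cohomology in degrees at most~$n$.

The only face map that changes~$\mu_0$ raises its height by at least~$1$, and the heights are bounded above by~\eqref{height bound}.
So the complex is an increasing union of subcomplexes, each with a finite filtration by~$\height\mu_0$, and it suffices to treat the associated graded.

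The right adjoint of~$\sigma^*$ is $\sigma_*=R\Gamma(\ker\sigma,-)$, where we identify $\gQ/\ker\sigma$ with~$\gQ$.
Hence the summand of the associated graded of $\HH_S(W)$ indexed by~$\mu_0$ is $B_S(\sigma_*(\mu_0\otimes W))$, where
\[
B_S(Y')=\bigoplus\RHom(\mu_0,\mu_1)[1]\otimes\cdots\otimes\RHom(\mu_{l-1},\mu_l)[1]\otimes\RHom(\mu_l,Y')
\]
is the bar complex on sequences in~$S$ starting at~$\mu_0$. It is zero if $\mu_0\notin S$.
If $\mu_0,\nu\in S$, the bar resolution shows that $B_S(\nu)$ is~$k$ for $\nu=\mu_0$, and is acyclic otherwise. The same is true of $B_X(\nu)$ for all $\nu\in X$.

The exact functor $B_X/B_S$ thus kills every $\nu\in S$ when $\mu_0\in S$, and every $\nu\ne\mu_0$ when $\mu_0\notin S$.
It also preserves lower bounds on cohomological degrees, since each $\RHom(\mu_{c},\mu_{c+1})[1]$ lies in nonnegative degrees.
It remains to check that it kills every weight~$\nu$ of $H^i\sigma_*(\mu_0\otimes W)$, for $i\le n$.
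By Section~\ref{loop groups}, such a weight satisfies
\[
q|\bar\nu|\le|\bar\mu_0|+C_0+nq=|\bar\mu_0|+(q-1)C.
\]
So $\nu\in S$ if $\mu_0\in S$, and $|\bar\nu|<|\bar\mu_0|$ if $\mu_0\notin S$.
\end{proof}

\subsection{From weights to nilpotence.}
In this subsection~$j$ is an integer.

\begin{lemma}\label{digits}
For every~$c$ there exists~$M$, depending only on~$c$ and~$p$, with the following property.
If every weight of a rational representation of~$\gS_j$ is a sum of at most~$c$ terms of the form~$\pm p^r$, then the representation is killed by~$\mathfrak u_j^M$.
\end{lemma}
\begin{proof}
The upper unipotent subgroup of~$\gS_j$ is a product of copies of~$\mathbb G_a$.
Its algebra of distributions is generated by commuting elements, each of which raises weights by~$2p^r$ for some~$r$.
On any finite-dimensional subrepresentation, the elements of~$\mathfrak u_j$ act as polynomials in these generators without constant term.

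Suppose that a product of~$M$ generators, with exponents $r_1,\ldots,r_M$, does not kill some weight vector.
Then no subproduct kills it.
Hence, for every subsum~$s$ of $p^{r_1}+\cdots+p^{r_M}$, the integer~$2s$ is a sum of at most~$2c$ terms~$\pm p^r$.

Count the positions at which two consecutive base~$p$ digits of a nonnegative integer differ.
Adding or subtracting a power of~$p$ raises this number by at most~$3$.
Taking the positive terms first, we see that it is at most~$6c$ for~$2s$.
On the other hand, if~$M$ is large, then either the~$r_i$ take many values or one value is repeated many times.
In both cases some subsum~$s$ is a sum of $6c+1$ powers of~$p$ whose exponents differ pairwise by at least~$2$.
This is a contradiction.
\end{proof}

If $Y\in\cD(\gH_j)$, then~$U_j$ acts on $H^n(\gM_j,Y_\sigma\otimes W_j)$, because conjugation by a $k$-point commutes with~$\sigma$.
This action need not be algebraic, but it satisfies a bound of the same kind.

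\begin{lemma}\label{twisted bound}
For all $n,d,C$ there exists~$M$, independent of $j$, $E$ and~$W$, with the following property.
If $Y\in\cD(\gH_j)$ has cohomology in nonnegative degrees and weights in $[-C,C]$, then $H^n(\gM_j,Y_\sigma\otimes W_j)$ is killed by~$\mathfrak u_j^M$.
\end{lemma}
\begin{proof}
By the hypercohomology spectral sequence, we can assume that~$Y$ is a module.
Put $\gH'=\gM_j\rtimes\gS_j$, so that $\gH_j\subset\gH'\times\gH'$.
We claim that~$Y$ embeds in the restriction of a finite-dimensional $\gH'\times\gH'$-module~$Y'$, whose weights for each factor lie in $[-2C,2C]$.

By duality, it is equivalent to write~$Y$ as a quotient of such a module.
Let $\mathfrak a\subset\operatorname{End}(Y)$ be the image of the algebra of distributions of the first copy of~$\gM_j$.
Then~$\gH'$ acts on~$\mathfrak a$, with~$\gM_j$ acting by left multiplication and~$\gS_j$ by conjugation.
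It also acts on~$Y$, using the second copy of~$\gM_j$.
Since the two copies commute, the action map $\mathfrak a\boxtimes Y\to Y$ is an $\gH_j$-equivariant surjection. This proves the claim.

Now $Y'_\sigma\otimes W_j$ is a representation of~$\gH'$ with weights bounded in terms of $C$, $d$ and~$q$.
So the action of~$U_j$ on $H^n(\gM_j,Y'_\sigma\otimes W_j)$ comes from a rational action of~$\gS_j$.
By Section~\ref{loop groups}, each of its weights is the sum of a bounded integer and at most~$2n$ terms~$\pm p^r$. Hence Lemma~\ref{digits} applies to it.
The weights of $Y'/Y$ lie in $[-4C,4C]$, so we conclude by induction on~$n$ from the exact sequence
\[
H^{n-1}(\gM_j,(Y'/Y)_\sigma\otimes W_j)\to H^n(\gM_j,Y_\sigma\otimes W_j)\to H^n(\gM_j,Y'_\sigma\otimes W_j).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{bounded degree}.}
Let $x\in H^n(\gM_{j_0}(k),W_{j_0})$, and put $\gQ=\hat\gI/\gN_{E+3j_0}$.
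Conjugation by~$\gamma^{j_0}$ identifies~$\gM_{j_0}$ with the subgroup $\gN_{3j_0}/\gN_{E+3j_0}$ of~$\gQ$.
It also makes~$W_{j_0}$ into a representation of~$\gQ$, and maps $\gS_{j_0}\cap\gS_{j_0+1/2}$ to~$\gQ$.

Choose a finite-dimensional $\hat\gI$-submodule $W'\subset\cO(\gI/\gN_{3j_0})$ that surjects onto the space of functions on the finite group $I/N_{3j_0}$.
This choice depends only on~$j_0$.
The surjection splits over $I/N_{3j_0}$, since its target is a free module.
By Shapiro's lemma, $x$ is therefore obtained from a class in $H^n(\gQ(k),W_{j_0}\otimes W')$ by restricting to~$\gM_{j_0}(k)$ and applying the $\gM_{j_0}$-equivariant map $W'\to k$ of evaluation at the identity.

Apply Lemma~\ref{contraction} to this class, and restrict the resulting complex.
We obtain a complex~$Y_{j_0}$ of representations of
\[
(\gM_{j_0}\times\gM_{j_0})\rtimes(\gS_{j_0}\cap\gS_{j_0+1/2})
\]
and a morphism $Y_{j_0}\to\cO(\gM_{j_0})$, such that~$x$ comes from $H^n(\gM_{j_0},(Y_{j_0})_\sigma\otimes W_{j_0})$.
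The weights of~$Y_{j_0}$ lie in $[-C,C]$, for some~$C$ depending only on $n,d,j_0$.

Suppose that $Y_i\to\cO(\gM_i)$ has been constructed, and put $i'=i+\frac12$.
Pull~$Y_i$ back to $(\gM_{i'}\times\gM_{i'})\rtimes(\gS_i\cap\gS_{i'})$.
This is a subgroup of~$\gH_{i'}$ with quotient~$\bP^1$.
Let $Y_{i'}\in\cD(\gH_{i'})$ be the image of~$Y_i$ under the left adjoint to restriction.
By~\eqref{Demazure weights}, its weights still lie in $[-C,C]$.
Since $\cO(\gM_{i'})$ is a representation of~$\gH_{i'}$, adjunction factors $Y_i\to\cO(\gM_i)\to\cO(\gM_{i'})$ through an $\gH_{i'}$-equivariant morphism $Y_{i'}\to\cO(\gM_{i'})$.

Continuing in this way we reach $Y_j\to\cO(\gM_j)$, which factors through $\tau^{\ge0}Y_j$.
The image of~$x$ in $H^n(\gM_j(k),W_j)$ thus lies in the image of the $U_j$-equivariant map
\[
H^n(\gM_j,(\tau^{\ge0}Y_j)_\sigma\otimes W_j)\to H^n(\gM_j,\cO(\gM_j)_\sigma\otimes W_j)=H^n(\gM_j(k),W_j).
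\]
The theorem now follows from Lemma~\ref{twisted bound}.\qed

\section{Close local fields.}

\subsection{Ultraproducts.}\label{ultraproducts}
Let $(K_\nu,\varpi_\nu)$, for $\nu\ge1$, be a sequence of $p$-adic fields with residue field~$k$ and $e_\nu\to\infty$.
Fix a nonprincipal ultrafilter~$\cU$, and write $\prod_\cU$ for ultraproducts.
Let $\cO^*=\prod_\cU\cO_{K_\nu}$, $\varpi=(\varpi_\nu)$ and $R=\cO^*[1/\varpi]$.
We have $\cO^*/\varpi^a=k[t]/t^a$, and the map $\cO^*\to k[[t]]$ is surjective.
Its kernel $\bigcap_a\varpi^a\cO^*$ is an ideal of~$R$, with quotient~$F$.

Since~$G(F)$ is generated by root subgroups, the map $G(R)\to G(F)$ is surjective.
The preimages of $G(\cO_F)$, $N_a(F)$ and~$I$ are the ultraproducts of the corresponding subgroups of~$G(K_\nu)$.
The same holds for~$P_J$, by the Bruhat decomposition.
More generally, the preimage of a compact open subgroup $H\subset G(F)$ is a finite union of cosets of some $\prod_\cU N_a(K_\nu)$, and so has the form $\prod_\cU H_\nu$ for compact open subgroups $H_\nu\subset G(K_\nu)$.

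It follows that conjugation by~$G(R)$ makes
\[
\cG^n=\varinjlim_a\prod\nolimits_\cU H^n(N_a(K_\nu),k)=\varinjlim_H\prod\nolimits_\cU H^n(H_\nu,k)
\]
into a smooth representation of~$G(F)$.

\begin{thm}\label{germs}
For every~$n$, the group~$G(F)$ acts trivially on~$\cG^n$, and restriction is an isomorphism $\prod_\cU H^n(G(K_\nu),k)\to\cG^n$.
\end{thm}
\begin{proof}
Call a representation of~$U(R)$ \emph{locally nilpotent} if every vector is killed by a power of the augmentation ideal.
Call it \emph{unipotent} if it has a finite filtration with locally nilpotent quotients.
Unipotent representations are closed under subquotients and extensions, and a nonzero one has a nonzero fixed vector.
We first prove that~$\cG^n$ is unipotent.

Use the notation of Section~\ref{polynomiality} for $L=K_\nu$, with $E=\lfloor e_\nu/2\rfloor$, omitting the index~$\nu$.
For $c\ge1$, and a sequence~$W$ of coefficient systems of fixed degree and length at most~$E$, put
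\[
\cB^n(c,W)=\varinjlim_j\prod\nolimits_\cU H^n(\Gamma_j(0)/\Gamma_j(cE),W_j).
\]
This is a representation of $U(R)=\bigcup_j\prod_\cU U_j$.

Fix $j_0<j$. For $\cU$-almost all~$\nu$ we have $E+3j\le e$.
After conjugating by~$\gamma^j$, the group $\Gamma_j(0)/\Gamma_j(E)$, the module~$W_j$, and the action of~$U_j$ on both, depend only on the ring $\cO_K/\varpi^{E+3j}=k[t]/t^{E+3j}$.
The transition maps between the indices~$j_0$ and~$j$ multiply the root coordinates by fixed powers of~$\varpi$.
So all of these data coincide with those for~$F$.
The bound~$M$ of Theorem~\ref{bounded degree} is independent of~$\nu$ and~$j$, and so $\cB^n(1,W)$ is locally nilpotent.

For $l\le u$, the congruence isomorphism followed by division by~$\varpi^u$ identifies $\Gamma_j(u)/\Gamma_j(u+l)$ with~$Z_j(l)$.
This is compatible with conjugation and with the transition maps.
Ultraproducts and filtered colimits are exact, so we obtain $U(R)$-equivariant Hochschild--Serre spectral sequences
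\[
\cB^r\bigl(c,W\otimes H^s(Z_\bullet(E),k)\bigr)\Rightarrow\cB^{r+s}(c+1,W).
\]
The coefficients on the left are finite direct sums of coefficient systems.
By induction on~$c$, all the $\cB^n(c,W)$ are unipotent.

We may assume that $e\ge3$, so that $6E\ge2e$. By~\eqref{uniform}, $H^s(\Gamma_j(6E),k)=\wedge^sZ_j(e)^\vee$.
The module~$Z_j(e)$ has a filtration with quotients $Z_j(E)$, $Z_j(E)$ and $Z_j(e-2E)$.
So $\wedge^sZ_j(e)^\vee$ has a filtration, with a number of steps independent of~$j$ and~$\nu$, whose quotients are coefficient systems of degree~$s$ and length at most~$E$.
The groups~$\Gamma_j(0)$ are cofinal with the~$N_a$.
Hence the spectral sequence for $\Gamma_j(6E)\subset\Gamma_j(0)$ shows that~$\cG^n$ is unipotent.

Let~$\pi$ be the quotient of~$\cG^n$ by its $\SL_2(F)$-invariants, where~$\SL_2(F)$ acts through~$\iota$.
If $\pi\ne0$, it contains a nonzero vector fixed by~$U(F)$.
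The stabilizer of this vector is open, and~$\SL_2(F)$ is generated by its upper unipotent subgroup together with any nontrivial lower unipotent element.
So the vector is fixed by~$\SL_2(F)$.
Since~$\SL_2(F)$ is perfect, its lifts to~$\cG^n$ are fixed too, which is a contradiction.
Thus the kernel of the action of~$G(F)$ on~$\cG^n$ contains~$U(F)$.
Since $G(F)$ is perfect and simple modulo its centre, the action is trivial.

For the second claim, let $k\to\cI_\nu^\bullet$ be an injective resolution in the category of smooth representations of~$G(K_\nu)$.
Let $\cI^\bullet\subset\prod_\cU\cI^\bullet_\nu$ be the subcomplex of vectors fixed by $\prod_\cU N_a(K_\nu)$ for some~$a$.
It is a complex of smooth representations of~$G(F)$ with cohomology~$\cG^*$, and
\[
(\cI^\bullet)^H=\prod\nolimits_\cU(\cI_\nu^\bullet)^{H_\nu}
\]
for every compact open~$H$.
The cohomology of a fixed finite group commutes with ultraproducts, so each~$\cI^s$ is acyclic for every such~$H$.
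Comparing~\eqref{building} for~$F$ and for the~$K_\nu$, we see that~$\cI^s$ is also acyclic for~$G(F)$, with invariants $\prod_\cU(\cI^s_\nu)^{G(K_\nu)}$.
We thus have a spectral sequence
\[
H^r(G(F),\cG^s)\Rightarrow\prod\nolimits_\cU H^{r+s}(G(K_\nu),k).
\]
By~\eqref{building}, the cohomology of~$G(F)$ commutes with direct sums.
So the first claim and Theorem~\ref{vanishing} show that the terms with $r>0$ vanish, and the edge map is an isomorphism.
\end{proof}

\begin{corollary}\label{finite level}
Let $n\ge0$ and $a\ge1$. There exists $a'\ge a$ such that the following are true for $e\gg0$ and all $i\le n$.
\begin{enumerate}
\item Restriction $H^i(G(K),k)\to H^i(N_a,k)$ is injective.
\item The groups $H^i(G(K),k)$ and $H^i(N_a,k)$ have the same image in $H^i(N_{a'},k)$.
\end{enumerate}
\end{corollary}
\begin{proof}
If~(2) fails for all~$a'$, then for every~$\nu\ge a$ we can find a field~$K_\nu$ with $e_\nu\ge\nu$, and a class $x_\nu\in H^i(N_a(K_\nu),k)$ whose restriction to~$N_\nu$ does not come from~$G(K_\nu)$.
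The degree~$i$ is the same for $\cU$-almost all~$\nu$.
Then $(x_\nu)$ contradicts the surjectivity in Theorem~\ref{germs}.
In the same way, a sequence of counterexamples to~(1) contradicts the injectivity.
\end{proof}

\subsection{Proof of Theorem~\ref{main}.}
Choose an injective resolution $k\to\cI^\bullet$ over~$G(K)$.
Choosing cocycle representatives, we realize
\[
A=\bigoplus_{s\le n}H^s(G(K),k)[-s]
\]
as a subcomplex of $(\cI^\bullet)^{G(K)}$ with zero differential.
For $a\le e$, let $C_a=(\cI^\bullet)^{N_a}/A$. This is a complex of $k[Q_a]$-modules in nonnegative degrees.
For $e\gg0$ and $s\le n$, Corollary~\ref{finite level}(1) identifies $H^s(C_a)$ with the cokernel of $H^s(G(K),k)\to H^s(N_a,k)$.
By part~(2), the map $H^s(C_a)\to H^s(C_{a'})$ is then zero.

Let~$a^+$ be obtained from $a\ge m$ by iterating $a\mapsto a'$ a total of $n+1$ times.
Each step raises the filtration of the hypercohomology spectral sequence in degrees at most~$n$. So, for $e\gg0$, the map
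\[
H^i(Q_a,V\otimes C_a)\to H^i(Q_{a^+},V\otimes C_{a^+})
\]
is zero for all $i\le n$ and all $k[Q_m]$-modules~$V$.
We have exact sequences, compatible as~$a$ varies,
\[
H^{i-1}(Q_a,V\otimes C_a)\to\bigl(H^*(Q_a,V)\otimes A\bigr)^i\xrightarrow{\varphi_a}H^i(G(\cO_K),V)\to H^i(Q_a,V\otimes C_a),
\]
where~$\varphi_a$ is the cup product of inflation and restriction.
Fix $a\ge m^+$ and $i\le n$.
It follows that, for $e\gg0$, the map~$\varphi_a$ is surjective, and its kernel is the kernel of inflation to~$Q_{a^+}$.
Writing~$H_a^r$ for the image of $H^r(Q_a,V)$ in $H^r(Q_{a^+},V)$, we obtain
\begin{equation}\label{almost there}
\bigoplus_{r+s=i}H_a^r\otimes H^s(G(K),k)\xrightarrow{\ \sim\ }H^i(G(\cO_K),V).
\end{equation}
The bound on~$e$ here depends on~$a$, but not on~$V$.

It remains to identify~$H_a^r$, for $r\le n$. This space does not depend on~$K$, so we are free to use auxiliary fields with~$e$ as large as we wish.
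If a class in $H^r(Q_a,V)$ dies on~$G(\cO_F)$, it dies on some~$Q_c$, hence on~$G(\cO_K)$ whenever $e\ge c$.
By~\eqref{almost there}, it dies on~$Q_{a^+}$.
So~$H_a^r$ is the image of $H^r(Q_a,V)$ in $H^r(G(\cO_F),V)$.

If $m^+\le a\le c$, apply~\eqref{almost there} to both~$a$ and~$c$, with the same~$K$.
The summands with $s=0$ show that the inclusion $H_a^r\subset H_c^r$ is an equality.
The union of these subspaces is $H^r(G(\cO_F),V)$, so they are all equal to it.
The theorem follows, with $b=m^+$.\qed

\begin{proof}[Proof of Corollary~\ref{finite group}]
The map $G(\cO_F)\to G(k)$ has a section, so inflation from~$G(k)$ to~$G(\cO_F)$ is injective.
The first claim is thus a consequence of Theorem~\ref{main} with $m=1$.

Since~$p$ divides the order of~$G(k)$, the finite group $H^n(G(k),\bZ_p)$ is nonzero for some $n>0$.
Choose a class in it with nonzero reduction modulo~$p$.
Its inflation to~$G(\cO_K)$ is a torsion class, and has nonzero reduction for $e\gg0$.
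\end{proof}

\subsection{Hecke algebras.}

\begin{proof}[Proof of Theorem~\ref{Kazhdan}]
Put $H=G(\cO_L)$. For a smooth representation~$V$ of~$H$, let
\[
V_\lambda=k[H\lambda(\varpi)H]\otimes_{k[H]}V.
\]
This is an exact functor of~$V$, and $\cE_L^i(V,V')_\lambda=\Ext^i_H(V,V'_\lambda)$.
The Yoneda product of $x\in\Ext^*_H(V',V''_\lambda)$ and $y\in\Ext^*_H(V,V'_\mu)$ is the composition of~$y$, of~$x_\mu$, and of the multiplication map $(V''_\lambda)_\mu\to\bigoplus_\kappa V''_\kappa$.

On modules of level~$a$, these functors and multiplication maps are determined by the finite bisets $H\lambda(\varpi)H/N_a$ and the multiplication maps between such bisets.
As in~\cite{Kazhdan}, we match the bisets for~$K$ and~$F$ by matching the elements $g_1\lambda(\varpi)g_2$, where $g_1,g_2\in H$ are taken modulo~$N_e$.
For $e\gg0$ this is a well-defined bijection, compatible with any given finite collection of multiplication maps.
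Indeed, along every sequence as in Section~\ref{ultraproducts}, it is induced by the homomorphism $G(R)\to G(F)$.

So, for $e\gg0$ and $\lambda\in\Lambda$, the module $\Hom_k(V,V'_\lambda)$ is the same for~$K$ and~$F$, and its level is bounded in terms of~$m$ and~$\Lambda$.
Theorem~\ref{main} gives the required isomorphisms.

The map~$\infl$ is defined by representing a class as a Yoneda extension of $k[Q_b]$-modules.
The functor $(-)_\mu$ on such modules, and the multiplication maps, are the same for~$K$ and~$F$ when $e\gg0$.
Hence~$\infl$ preserves Yoneda products.
Finally, $H^*(G(K),k)=\Ext^*_{G(K)}(k,k)$ acts graded-centrally on all $\Ext$-groups of~$G(K)$, through the tensor product.
On $\Ext^*_H(V,V'_\lambda)$ this action is the cup product with the restricted class.
This proves the compatibility with products.
\end{proof}

\begin{thebibliography}{CPSK77}

\bibitem[BNP12]{BNP} C.~Bendel, D.~Nakano and C.~Pillen, \emph{On the vanishing ranges for the cohomology of finite groups of Lie type}, Int. Math. Res. Not. (2012), 2817--2866.

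\bibitem[CPSK77]{CPSK} E.~Cline, B.~Parshall, L.~Scott and W.~van der Kallen, \emph{Rational and generic cohomology}, Invent. Math. \textbf{39} (1977), 143--163.

\bibitem[Del84]{Deligne} P.~Deligne, \emph{Les corps locaux de caract\'eristique~$p$, limites de corps locaux de caract\'eristique~$0$}, Repr\'esentations des groupes r\'eductifs sur un corps local, Hermann, 1984, 119--157.

\bibitem[Dha25]{Dhar} S.~Dhar, \emph{Kazhdan isomorphism over families and distinction under close local fields}, arXiv:2504.18893.

\bibitem[DLH25]{DLH} A.~Dotto and B.~V.~Le~Hung, \emph{Cohomology of $p$-adic Chevalley groups}, arXiv:2507.13500.

\bibitem[DS95]{DS} V.~Drinfeld and C.~Simpson, \emph{$B$-structures on $G$-bundles and local triviality}, Math. Res. Lett. \textbf{2} (1995), 823--829.

\bibitem[Fal03]{Faltings} G.~Faltings, \emph{Algebraic loop groups and moduli spaces of bundles}, J. Eur. Math. Soc. \textbf{5} (2003), 41--68.

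\bibitem[Gan21]{Ganapathy} R.~Ganapathy, \emph{A Hecke algebra isomorphism over close local fields}, arXiv:2103.12363.

\bibitem[Jan03]{Jantzen} J.~C.~Jantzen, \emph{Representations of algebraic groups}, second ed., Amer. Math. Soc., 2003.

\bibitem[Kaz86]{Kazhdan} D.~Kazhdan, \emph{Representations of groups over close local fields}, J. Analyse Math. \textbf{47} (1986), 175--179.

\bibitem[Laz65]{Lazard} M.~Lazard, \emph{Groupes analytiques $p$-adiques}, Publ. Math. IH\'ES \textbf{26} (1965), 389--603.

\bibitem[LH24]{LiHuerta} S.~D.~Li-Huerta, \emph{On close fields and the local Langlands correspondence}, arXiv:2407.07063.

\bibitem[Mat69]{Matsumoto} H.~Matsumoto, \emph{Sur les sous-groupes arithm\'etiques des groupes semi-simples d\'eploy\'es}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{2} (1969), 1--62.

\bibitem[Moo68]{Moore} C.~Moore, \emph{Group extensions of $p$-adic and adelic linear groups}, Publ. Math. IH\'ES \textbf{35} (1968).

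\bibitem[Pol11]{Polishchuk} A.~Polishchuk, \emph{Lefschetz type formulas for dg-categories}, arXiv:1111.0728.

\bibitem[PR08]{PR} G.~Pappas and M.~Rapoport, \emph{Twisted loop groups and their affine flag varieties}, Adv. Math. \textbf{219} (2008), 118--198.

\bibitem[SW92]{SW} A.~Suslin and M.~Wodzicki, \emph{Excision in algebraic $K$-theory}, Ann. of Math. \textbf{136} (1992), 51--122.

\bibitem[Tel98]{TelemanBWB} C.~Teleman, \emph{Borel--Weil--Bott theory on the moduli stack of $G$-bundles over a curve}, Invent. Math. \textbf{134} (1998), 1--57.

\bibitem[Tel00]{TelemanQ} C.~Teleman, \emph{The quantization conjecture revisited}, Ann. of Math. \textbf{152} (2000), 1--43.

\end{thebibliography}
\end{document}
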